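# The Kneser–Tits problem for exceptional groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exceptional Tits indices for which the Kneser–Tits conjecture holds over all fields. It fails for exactly three of them, $E_{7,1}^{66}$, $E_{8,1}^{91}$ and $E_{8,1}^{133}$, and for each of these it fails in every characteristic. For example, there is an isotropic group of type $E_8$ over $\mathbb Q(t_1,\dots,t_6)$ whose group of rational points has a subgroup of index two.

## 1. Introduction

Let $G$ be a simply connected, absolutely almost simple, isotropic group over a field $k$. Let $G(k)^+$ be the subgroup generated by the $k$-points of the unipotent radicals of the parabolic $k$-subgroups. The Kneser–Tits conjecture predicted the triviality of the Whitehead group
$$W(k,G)=K_1^G(k)=G(k)/G(k)^+ .$$
This is the basic case of the non-stable $K_1$-functor. Voronetsky [V] recently proved solvability theorems for that functor over rings in isotropic rank at least 2, and asked what happens in rank 1.

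**Previous results.** The conjecture holds over local and global fields (see [Gi09]). Česnavičius [Če] proved it over fields of separable dimension at most 2, where the last open index was $E_{7,1}^{66}$. Over general fields it fails for some classical groups, as Platonov discovered [Pl].

For exceptional groups over arbitrary fields, it is known in the following cases.

* All indices of relative rank at least 2. See [PR] and [Gi09, §6]. The last two cases were $E_{8,2}^{66}$ (Parimala–Tignol–Weiss [PTW]) and $E_{8,2}^{78}$ (Alsaody–Chernousov–Pianzola [ACP], Thakur [Tha]).
* The rank one indices $F_{4,1}^{21}$ [Ti78], ${}^{3,6}D_{4,1}^{9}$ (Prasad [Pr]), ${}^2E_{6,1}^{29}$ (Garibaldi [Ga]) and $E_{7,1}^{78}$ [ACP, Tha].

By Tits's tables [Ti66], the other isotropic exceptional indices are
$${}^2E_{6,1}^{35},\qquad E_{7,1}^{48},\qquad E_{7,1}^{66},\qquad E_{8,1}^{91},\qquad E_{8,1}^{133}.$$
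Their anisotropic kernels have types ${}^2A_5$, $D_5+A_1$, $D_6$, $D_7$ and $E_7$. Gille [Gi15] constructed non-rational groups of exceptional type using the defect of weak approximation. I know of no earlier counterexample of exceptional type to the Kneser–Tits conjecture.

**Theorem 1.** *Let $I$ be the Tits index of an isotropic group of type ${}^{3,6}D_4$, $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$.*

*(a) If $I\notin\{E_{7,1}^{66},E_{8,1}^{91},E_{8,1}^{133}\}$, then $W(k,G)=1$ for every field $k$ and every simply connected $k$-group $G$ of index $I$.*

*(b) If $I$ is one of these three indices, then in every characteristic there are a finitely generated field $k$ and a simply connected $k$-group $G$ of index $I$ with $W(k,G)\ne1$.*

The main new result is (b). For (a) we only have to treat ${}^2E_{6,1}^{35}$ and $E_{7,1}^{48}$. I have not found these two cases in the literature, but they follow quickly from the methods of [PTW]. Part (b) follows from two more precise statements.

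**Theorem 2.** *Let $\kappa$ be any field with a separable quadratic extension. Let $(I,r)$ be $(E_{7,1}^{66},4)$ or $(E_{8,1}^{133},6)$, and put*
$$k=\kappa(t_1,\dots,t_r),\qquad F=\kappa((t_1))\cdots((t_r)).$$
*There are a simply connected $k$-group $G$, of index $I$ over both $k$ and $F$, and a homomorphism $\varepsilon\colon W(F,G)\to\{\pm1\}$ that is nontrivial on the image of $G(k)$. If $\operatorname{char}\kappa=0$, then $\varepsilon$ is an isomorphism.*

Call an extension $\tilde\kappa/\kappa$ *triquadratic* if it is Galois with group $(\mathbb Z/2)^3$. Denote its seven quadratic subfields by $\kappa_v$ and put
$$\Delta(\tilde\kappa/\kappa)=\Big(\bigcap_v N_{\kappa_v/\kappa}(\kappa_v^\times)\Big)\Big/\ \kappa^{\times2}N_{\tilde\kappa/\kappa}(\tilde\kappa^\times).$$

**Theorem 3.** *For every triquadratic extension $\tilde\kappa/\kappa$ there is a group $G$ of index $E_{8,1}^{91}$ over $k=\kappa(t_1,t_2,t_3)$ with a surjection $W(k,G)\to\Delta(\tilde\kappa/\kappa)$. In every characteristic there is such an extension with $\kappa$ finitely generated and $\Delta(\tilde\kappa/\kappa)\neq1$.*

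None of the counterexamples is a retract rational variety. In particular, the rationality of simply connected groups of index $E_{7,1}^{66}$, asserted in the preprint [Thg], does not hold.

**Method.** We twist a group by a generic torsor under $A=\mu_2^r$. A Newton polygon degenerates any rational curve on the twisted group into a chain of curves, each fixed pointwise by the kernel of a character of $A$. For Theorem 2, no such chain can join the identity to a lift of the element $-1$ of the Weyl group.

Several ingredients have precedents. Iterated Laurent series go back to [Pl]. Fixed points of finite abelian groups on projective varieties are used in [RY], and wonderful compactifications are used to specialize $R$-equivalence in [C+]. The subgroup generated by the 2-torsion of a torus and a lift of $-1$ appears in [CS]. Section 5 adapts Merkurjev's multiplier invariant [Me2] and Gille's use of triquadratic extensions [Gi97].

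## 2. Preliminaries

Two $k$-points of a variety are *directly $R$-equivalent* if they are the values at $0$ and $\infty$ of a rational map from $\mathbb P^1_k$. This relation generates $R$-equivalence. For a connected linear group $J$, the class $RJ(k)$ of the identity is a normal subgroup, with quotient $J(k)/R$.

Let $k$ be infinite and let $G$ be as in the introduction. By [Gi09, Théorème 7.2],
$$W(k,G)=G(k)/R. \tag{1}$$
The next lemma is standard.

**Lemma 2.1.** *Let $L$ be a Levi subgroup of a parabolic $k$-subgroup of $G$, and let $S$ be a split central torus of $L$. Then the maps*
$$G(k)/R\longleftarrow L(k)/R\longrightarrow (L/S)(k)/R$$
*are isomorphisms.*

*Proof.* The left map is onto because $G(k)=G(k)^+L(k)$ and unipotent radicals are affine spaces. On a group, $R$-equivalent points are directly $R$-equivalent, since curves can be multiplied. A curve with endpoints in $L$ lies in the open cell $U^-\times L\times U^+$ near $0$ and $\infty$, so it can be projected to $L$. This proves injectivity.

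The $S$-torsors over $k$, and over the semilocal ring of $\mathbb P^1$ at $\{0,\infty\}$, are trivial. So points and curves lift from $L/S$ to $L$. Since $S(k)\subset RL(k)$, the right map is bijective. ∎

We also use the biquadratic lemma, valid in all characteristics [PTW, §2]. If $k_1,k_2$ are distinct quadratic extensions of $k$, then
$$N(k_1^\times)\cap N(k_2^\times)=k^{\times2}\,N\big((k_1k_2)^\times\big). \tag{2}$$

## 3. Degenerating rational curves

Fix a field $\kappa$ and an integer $r\geq1$. Put
$$K=\kappa((x_1))\cdots((x_r)),\qquad t_i=x_i^2,\qquad F=\kappa((t_1))\cdots((t_r)).$$
Let $A=\mu_2^r$, regarded as a group scheme, and let $\Gamma=(\mathbb Z/2)^r$ be its character group. For $\chi\in\Gamma$, let $x^\chi$ be the corresponding monomial with exponents 0 or 1. Then $K=\bigoplus_\chi x^\chi F$, and $\operatorname{Spec}K\to\operatorname{Spec}F$ is an $A$-torsor. This torsor is already defined over $\kappa(t_1,\dots,t_r)$.

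For a quasi-projective $\kappa$-variety $Y$ with an action of $A$, write $Y'$ for its twist by this torsor. Thus $Y'_K=Y_K$. A subvariety of $Y$ fixed pointwise by $A$ is also a subvariety of $Y'$. A representation of $A$ is a graded space $U=\bigoplus_\chi U_\chi$, and
$$U'=\bigoplus_\chi U_\chi\otimes x^\chi F\subset U\otimes K,\qquad \mathbb P(U)'=\mathbb P(U').$$

The field $K$ has a henselian valuation with residue field $\kappa$ and lexicographically ordered value group $\mathbb Z^r$, in which $x^m$ has value $m$. Let $\mathcal O$ be the valuation ring and $\mathfrak m$ its maximal ideal. Every nonzero $\xi\in U\otimes K$ can be written uniquely as
$$\xi=x^m(u+\zeta),\qquad m\in\mathbb Z^r,\quad 0\neq u\in U,\quad \zeta\in U\otimes\mathfrak m .$$
We call $x^mu$ the *leading term* of $\xi$. The point $[u]\in\mathbb P(U)(\kappa)$ is the reduction of $[\xi]$. If $\xi\in U'$, then $u\in U_{m\bmod 2}$, so the reduction is fixed by $A$.

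Let $Y\subset\mathbb P(U)$ be closed. An *elementary curve of type $\chi$* on $Y$ is a polynomial
$$c(z)=c_0+c_1z+\dots+c_ez^e\in U[z],\qquad c_0\ne0,\quad c_e\neq0,$$
that satisfies the homogeneous equations of $Y$ and has $c_i\in U_{\chi_0+i\chi}$ for some fixed $\chi_0$. We say that it joins $[c_0]$ and $[c_e]$.

**Proposition 3.1.** *Let $f\colon\mathbb P^1_F\to\mathbb P(U')$ be a morphism whose base change to $K$ lands in $Y_K$. Then the reductions of $f(0)$ and $f(\infty)$ are joined by a finite chain of elementary curves on $Y$.*

*Proof.* Write $f=[\xi(s)]$ with $\xi(s)=\sum_{j=0}^d\xi_js^j$, where $\xi_j\in U'$ and $\xi_0,\xi_d\ne0$. Let $J=\{j:\xi_j\neq0\}$, and let $x^{m_j}u_j$ be the leading term of $\xi_j$ for $j\in J$. We must join $[u_0]$ to $[u_d]$.

For $\gamma\in\mathbb Q^r$, let $J_\gamma$ be the set of $j\in J$ at which $m_j+j\gamma$ takes its minimum value $m$. After adjoining roots of the $x_i$, the polynomial $x^{-m}\xi(x^\gamma z)$ is defined, is integral, and satisfies the equations of $Y$. So its reduction
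$$\sum_{j\in J_\gamma}u_jz^j$$
also satisfies these equations.

Let $a=\min J_\gamma$, and let $b$ be the least positive integer with $b\gamma\in\mathbb Z^r$. For $j\in J_\gamma$ we have $(j-a)\gamma=m_a-m_j\in\mathbb Z^r$. Hence $j=a+ib$ and $m_j=m_a-ib\gamma$ for some $i\ge0$. The reduction is therefore $z^ac(z^b)$, where $c$ is an elementary curve of type $b\gamma\bmod2$. This curve joins $[u_{\min J_\gamma}]$ and $[u_{\max J_\gamma}]$.

Now take the lower convex hull of the points $(j,m_j)$. Explicitly, put $j_0=0$. If $j_h<d$, let $-\gamma_h$ be the least of the slopes
$$(m_j-m_{j_h})/(j-j_h),\qquad j\in J,\ j>j_h,$$
and let $j_{h+1}$ be the largest index attaining it. The successive slopes increase strictly, so $\min J_{\gamma_h}=j_h$ and $\max J_{\gamma_h}=j_{h+1}$. The corresponding elementary curves form the required chain. ∎

Now let $H$ be a semisimple $\kappa$-group with a maximal $\kappa$-torus $T$, absolute root system $\Phi$ and Weyl group $\Omega$. Let $\iota\colon A\to T$ be a homomorphism, and let $A$ act on $H$ by conjugation. Put
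$$\Omega_A=\{w\in\Omega: w\circ\iota=\iota\},\qquad \Phi_\chi=\{\alpha\in\Phi:\alpha\circ\iota=\chi\}.$$
Let $\Omega_\chi$ be the subgroup generated by the reflections in the roots of $\Phi_\chi$.

Recall that the centralizer of a diagonalizable group scheme acting on a smooth affine group is smooth, and its Lie algebra is the fixed subalgebra. In a reductive group, its identity component is reductive [CGP, A.8.10, A.8.12]. So if $\Phi_0=\varnothing$, the centralizer $Z=Z_H(A)$ has identity component $T$. It then normalizes $T$, and we obtain a homomorphism $Z(\kappa)\to\Omega_A$ with kernel $T(\kappa)$.

**Proposition 3.2.** *Suppose that*

1. *$T$ is anisotropic over $\kappa$;*
2. *$\Phi_0=\varnothing$;*
3. *$\Omega_\chi\cap\Omega_A=1$ for every $\chi\in\Gamma$.*

*Then $H'$ is anisotropic over $F$, we have $H'(F)\subset H(\mathcal O)$, and reduction maps $H'(F)$ into $Z(\kappa)$. The composite*
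$$H'(F)\to Z(\kappa)\to\Omega_A$$
*factors through $H'(F)/R$.*

*Proof.* **Step 1: a compactification.** Let $X$ be the wonderful compactification of $H^{\rm ad}$; see [BK, §6.1], and [Li] for non-split groups. It is a smooth projective $\kappa$-variety with an action of $H\times H$. Over a separable closure, each boundary orbit has a unique equivariant morphism onto the variety of parabolic subgroups of a certain proper type, on which $H\times H$ acts through its first factor. By uniqueness, these morphisms are compatible with the Galois action.

Choose a faithful representation $V$ of $H$. Let $Y$ be the closure of $H$ in $X\times\mathbb P(\operatorname{End}V\oplus\kappa)$. Since $H\to H^{\rm ad}$ is finite, $H$ is open in $Y$ and $Y\smallsetminus H$ maps to the boundary of $X$. Let $H$ act by conjugation. A linearized very ample line bundle on $X$ and the Segre embedding give an equivariant closed embedding $Y\subset\mathbb P(U)$, for some representation $U$ of $H$.

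**Step 2: every $A$-fixed $\kappa$-point of $Y$ lies in $Z(\kappa)$.** It suffices to show that such a point lies in $H$. If not, Step 1 gives a proper parabolic $\kappa$-subgroup $P$ normalized by $A$. Then $\iota(A)\subset P$.

The group $P/R_u(P)$ contains a central split torus $\mathbb G_m$. Let $B\subset P$ be its preimage. The group $A$ acts on $B$ and acts trivially on the quotient $\mathbb G_m$. Since $A$ is diagonalizable, $\operatorname{Lie}(B)^A\to\operatorname{Lie}(\mathbb G_m)$ is onto. So the smooth connected group $Z_B(A)^0$ maps onto $\mathbb G_m$. But it is a subgroup of $Z^0=T$, which is anisotropic. This is a contradiction.

**Step 3: integrality.** Let $g\in H'(F)$. Its reduction is an $A$-fixed point of $Y(\kappa)$, so it lies in $Z(\kappa)$. Since $H$ is open in $Y$ and $\mathcal O$ is local, $g\in H(\mathcal O)$.

A nontrivial cocharacter of $H'$, evaluated at $t_1$, would give an element with a non-integral eigenvalue on $V\otimes K$. Hence $H'$ is anisotropic.

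**Step 4: $R$-invariance.** By Proposition 3.1, it suffices to show that the endpoints $g_0,g_\infty$ of an elementary curve of type $\chi$ on $Y$ have the same image in $\Omega_A$. They lie in $Z(\kappa)$ by Step 2.

The subgroup $A_\chi=\ker\chi$ acts on all coefficients of the curve by the same character, so it fixes the curve pointwise. The open subset of $\mathbb P^1$ that maps into $H$ is connected, contains $0$ and $\infty$, and maps into $Z_H(A_\chi)$. Therefore
$$g_0^{-1}g_\infty\in Z_H(A_\chi)^0 .$$
This group is reductive, with maximal torus $T$ and root system $\Phi_\chi$. So the class of $g_0^{-1}g_\infty$ in the Weyl group lies in $\Omega_\chi\cap\Omega_A=1$. ∎

## 4. Proof of Theorem 2

### 4.1. A group over $\kappa$

Let $G_0$ be the split simply connected $\kappa$-group of type $E_\ell$, where $\ell=7$ or $8$. Let $T_0$ be a split maximal torus and $\Psi$ the root system, normalized by $(\alpha,\alpha)=2$. The system $\Psi$ contains $\ell$ pairwise orthogonal roots $\gamma_1,\dots,\gamma_\ell$. All roots are conjugate, so we may take $\beta=\gamma_1$ to be the highest root. Put
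$$w=s_{\gamma_2}\cdots s_{\gamma_\ell}=-s_\beta .$$

Let $n_i\in G_0(\kappa)$ be the standard lift of $s_{\gamma_i}$, so that $n_i^2=\gamma_i^\vee(-1)$. The $n_i$ commute, since orthogonal roots of $\Psi$ are strongly orthogonal. Choose a root $\delta$ with $(\delta,\beta)=1$ and put
$$n=n_2\cdots n_\ell\,\delta^\vee(-1).$$
This is a lift of $w$. Since $w\delta+\delta=\beta$, we get $n^2=\prod_{i=1}^\ell\gamma_i^\vee(-1)$. For any root $\alpha$,
$$\sum_i(\alpha,\gamma_i)\equiv\sum_i(\alpha,\gamma_i)^2=4\equiv0\pmod 2 .$$
So $n^2$ is central.

Choose a separable quadratic extension of $\kappa$. Twist $G_0$ by the cocycle that sends its nontrivial automorphism to $\operatorname{Int}(n)$. We obtain a $\kappa$-group $G_1$ with $n\in G_1(\kappa)$, and a maximal torus $T_1$ on whose characters the Galois group acts through $w$.

Since $w\beta=\beta$, the torus $S=\beta^\vee(\mathbb G_m)$ is split and $n$ centralizes it. The group $L=Z_{G_1}(S)$ is a Levi subgroup of a parabolic $\kappa$-subgroup. Its derived group $M$ is simply connected, with root system $\Phi=\Psi\cap\beta^\perp$. This system has type $D_6$ for $\ell=7$ and type $E_7$ for $\ell=8$. Put
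$$H=L/S,\qquad T=T_1/S,\qquad T_M=T_1\cap M .$$

Let $Q\subset P$ be the root and weight lattices of $\Phi$. The character lattice of $T_M$ is $P$, and that of $T$ is
$$\Lambda=\{\text{weights of }\Psi\text{ orthogonal to }\beta\},\qquad Q\subset\Lambda\subset P .$$
The Galois group acts on these lattices through $-1$. Hence $T$ is a product of one-dimensional norm-one tori. In particular it is anisotropic and rational.

The group scheme $T_M[2]$ has character group $P/2P$ with trivial Galois action, so it is $\mu_2^{\ell-1}$. Since $2P\subset Q$, it contains the centre $Z(M)$, which has order 4 for $D_6$ and order 2 for $E_7$. Choose a complement:
$$T_M[2]=Z(M)\times A .$$
Then $A\cong\mu_2^r$, with $r=4$ for $\ell=7$ and $r=6$ for $\ell=8$. Its character group is $Q/2P$, and a root restricts to its class modulo $2P$. The element $n$ acts on $T_M$ by inversion, so it centralizes $A$.

### 4.2. The hypotheses of Proposition 3.2

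We take for $\iota$ the natural map $A\to T$. Hypothesis 1 was checked above.

Nonzero vectors of $P$ have squared length at least $1$ for $D_6$, and at least $3/2$ for $E_7$. Half of a root has squared length $1/2$. So no root lies in $2P$, which is hypothesis 2.

Suppose that two roots satisfy $\alpha\equiv\alpha'\pmod{2P}$ and $\alpha'\neq\pm\alpha$. Changing the sign of $\alpha'$ if necessary, assume $(\alpha,\alpha')\ge0$. Then $(\alpha-\alpha')/2$ is a nonzero vector of $P$ of squared length at most 1. For $E_7$ this is impossible. For $D_6$, use the coordinates
$$\Phi=\{\pm e_i\pm e_j\},\qquad P=\mathbb Z^6\cup\big(\mathbb Z^6+(\tfrac12,\dots,\tfrac12)\big).$$
The vector must be some $\pm e_i$, so $\alpha$ and $\alpha'$ have the same support $\{i,j\}$. In both cases every $\Phi_\chi$ has rank at most 2. Therefore
$$-1\notin\Omega_\chi\quad\text{for all }\chi. \tag{3}$$

Next we show that
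$$\Omega_A=\{\pm1\}. \tag{4}$$
Clearly $-1\in\Omega_A$. Let $u\in\Omega_A$. The Weyl group acts trivially on $Z(M)$, so $u$ fixes the whole map $T_M[2]\to T$. Dually, $(u-1)\Lambda\subset2P$. In particular $u\alpha\equiv\alpha\pmod{2P}$ for every root $\alpha$.

For $E_7$ this gives $u\alpha=\pm\alpha$ for all $\alpha$. Non-orthogonal roots receive the same sign, and $\Phi$ is irreducible. So $u=\pm1$.

For $D_6$, the element $u$ preserves the support of every root. So it changes the signs of the coordinates in some subset $\Sigma\subset\{1,\dots,6\}$ and fixes the other coordinates. Some minuscule weight $\lambda$ of $\Psi$ is orthogonal to $\beta$, because the highest one is orthogonal to a subsystem $E_6$ and all roots are conjugate. This $\lambda$ lies in $\Lambda$ and has squared length $3/2$, so all its coordinates are $\pm\frac12$. The vector $(u-1)\lambda$ has coordinates $\pm1$ on $\Sigma$ and $0$ elsewhere. All coordinates of a vector in $2P$ have the same parity. Hence $\Sigma$ is empty or everything, and $u=\pm1$.

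This proves (4). Hypothesis 3 follows from (3) and (4).

### 4.3. The counterexample

Let $A$ act on $G_1$ by conjugation. Let $G$ be the twist of $G_1$ by the torsor of Section 3, taken over $k=\kappa(t_1,\dots,t_r)$. It contains the split torus $S$, with centralizer $L'$, and $L'/S=H'$.

By Proposition 3.2, $H'$ is anisotropic over $F$, and hence over $k$. So over both fields $G$ has relative rank one and anisotropic kernel of type $D_6$ or $E_7$. Its index is $E_{7,1}^{66}$ or $E_{8,1}^{133}$ respectively.

By (1), Lemma 2.1 and Proposition 3.2, we have a homomorphism
$$\varepsilon\colon W(F,G)\cong H'(F)/R\longrightarrow\Omega_A=\{\pm1\}.$$
The element $n\in L(\kappa)$ centralizes $A$, so it lies in $L'(k)\subset G(k)$. Its image in $H'(F)$ is a constant point, equal to its own reduction, and acts on $T$ by inversion. Thus $\varepsilon(n)=-1$. Since $G(k)^+\subset G(F)^+$, it follows that $W(k,G)\neq1$.

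### 4.4. Injectivity in characteristic zero

Let $g\in H'(F)$ have reduction in $T(\kappa)$. We show that $g$ is $R$-trivial. The rational torus $T$ is a subgroup of $H'$, so we may assume that $g$ reduces to $1$.

Put $N=|\operatorname{Aut}\Phi|$. The $N$-th power map of $H$ is étale at $1$. By Hensel's lemma there is a unique $h\in H(\mathcal O)$ that reduces to $1$ and satisfies $h^N=g$. By uniqueness, $h$ is fixed by the twisted action of $\operatorname{Gal}(K/F)$, so $h\in H'(F)$.

Since $H'$ is anisotropic and the characteristic is zero, $h$ is semisimple. It lies in a maximal $F$-torus $T_2$, which is split by an extension $E/F$ of degree dividing $N$. Then $g$ is a power of $h^{[E:F]}=N_{E/F}(h)$. This norm is the image of an $F$-point of the rational torus $R_{E/F}(T_{2,E})$, so it is $R$-trivial. This completes the proof of Theorem 2. ∎

*Remark.* For $\ell=7$ it is essential that $H$ is a half-spin group. For the adjoint group of type $D_6$, all even sign changes lie in $\Omega_A$ and hypothesis 3 fails. This is consistent with the $R$-triviality of $\mathrm{PGO}^+(q)$ for 12-dimensional forms in $I^3$, proved in [PTW].

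## 5. Proof of Theorem 3

We use Section 3 with $r=3$. Identify $\Gamma$ with the character group of $\operatorname{Gal}(\tilde\kappa/\kappa)$, so that the fields $\kappa_v$ are indexed by the nonzero $v\in\Gamma$. Write $\Delta=\Delta(\tilde\kappa/\kappa)$.

### 5.1. The group

Let $V=\bigoplus_vV_v$, where $V_0=0$ and $V_v=\kappa_v$ for $v\neq0$. Equip $V$ with the orthogonal sum $q_0$ of the norm forms $N_v$. Its twist is the 14-dimensional form
$$q=\mathop{\perp}_{v\neq0}\ t^vN_v$$
over $k$. It is anisotropic even over $F$. Indeed, the leading coefficient of a nonzero vector of $V'$ lies in some $V_v$, and $N_v$ is anisotropic.

The discriminant and the Clifford invariant of $q$ are trivial:

* If $\operatorname{char}\kappa\ne2$, write $\kappa_v=\kappa(\sqrt{d^v})$, where $d^v=d_1^{v_1}d_2^{v_2}d_3^{v_3}$. In the Witt ring, $q$ is the difference of the 3-fold Pfister forms $\perp_{v\in\Gamma}\langle t^v\rangle$ and $\perp_{v\in\Gamma}\langle t^vd^v\rangle$.
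* If $\operatorname{char}\kappa=2$, the Arf invariant corresponds to $\sum_v v=0$. The Clifford invariant is the sum of the quaternion classes $(\kappa_v,t^v)$. Expand this sum by bilinearity. The term with indices $(i,j)$ occurs once for each $v$ with $v_i=v_j=1$, which is an even number of times.

So $q$ comes from a cocycle with values in the split group $\mathrm{Spin}_{14}$. The split group $E_8$ has a Levi subgroup with derived group $\mathrm{Spin}_{14}$ and centre $\mathbb G_m$. Twisting by the cocycle gives a group $G$ with a Levi subgroup $L$ such that $L/\mathbb G_m=\mathrm{PGO}^+(q)$. Since $q$ is anisotropic, $G$ has index $E_{8,1}^{91}$. By (1) and Lemma 2.1,
$$W(k,G)\cong\mathrm{PGO}^+(q)(k)/R .$$

### 5.2. The invariant

Grade $U=\operatorname{End}V$ by
$$U_\chi=\{u: uV_v\subset V_{v+\chi}\text{ for all }v\}.$$
Then $U'=\operatorname{End}V'$. Let $Y\subset\mathbb P(U)$ be defined by the condition that $q_0\circ u=\mu(u)q_0$ for a scalar $\mu(u)$, possibly zero. Here $\mu(u)=q_0(ua)$ for any fixed vector $a$ with $q_0(a)=1$.

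Suppose that $0\ne u\in U_\chi$ and $[u]\in Y(\kappa)$. Then $u$ maps some homogeneous vector to a nonzero homogeneous vector, on which $q_0$ does not vanish. So $\mu(u)\ne0$ and $u$ is invertible. Since $uV_\chi\subset V_0=0$, we must have $\chi=0$. Thus $u$ is a similitude of each $N_v$, and $\mu(u)$ is a norm from each $\kappa_v$.

It follows that reduction, followed by $\mu$, defines a homomorphism
$$\rho\colon\mathrm{PGO}^+(q)(F)\to\Delta .$$
Consider the $\kappa$-torus
$$C=\Big\{(z_v)\in\prod_{v\neq0}R_{\kappa_v/\kappa}\mathbb G_m:\ \text{all }N_v(z_v)\text{ are equal}\Big\}.$$
It acts on $V$ by proper similitudes that preserve the grading, so $C_k\subset\mathrm{GO}^+(q)$. The map $\rho$ sends a point of $C(\kappa)$ to the class of its common norm. Hence $\rho$ is already surjective on $\mathrm{PGO}^+(q)(k)$.

### 5.3. The invariant factors through $R$-equivalence

We use the following standard fact.

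(∗) *If a nonsingular even-dimensional quadratic form over a discrete valuation ring has, over the fraction field, a similarity factor of odd valuation, then its reduction is hyperbolic.*

To see this, pass to the completion and split off hyperbolic planes until the remaining form has anisotropic reduction. The remaining form has the same similarity factors, by Witt cancellation. All its nonzero values have even valuation. So it must be the zero form.

By Proposition 3.1, it suffices to consider an elementary curve $c(z)=c_0+\dots+c_ez^e$ of type $\chi$ on $Y$ and to prove that
$$\mu(c_0)/\mu(c_e)\in\kappa^{\times2}N(\tilde\kappa^\times). \tag{5}$$
By §5.2 we have $c_0\in U_0$, so $c_i\in U_{i\chi}$. The polynomial $p=\mu(c(z))$ has constant term $\mu(c_0)\neq0$ and leading coefficient $\mu(c_e)$.

If $\chi=0$, put $y=z$. Then $p$ is a similarity factor of every $N_v$ over $\kappa(y)$.

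If $\chi\ne0$, put $y=z^2$. Then $c(z)$ preserves each $\kappa(y)$-space
$$\big(V_v\otimes\kappa(y)\big)\oplus\big(V_{v+\chi}\otimes z\kappa(y)\big).$$
So $p\in\kappa[y]$, and $p$ is a similarity factor of $N_\chi$ and of $N_v\perp yN_{v+\chi}$ for every $v\notin\{0,\chi\}$.

In both cases, factor $p=\mu(c_e)\prod\pi^{m_\pi}$ into monic irreducible polynomials $\pi\in\kappa[y]$. None of them is $y$, and the left side of (5) equals $\prod\pi(0)^{m_\pi}$. Fix a factor with $m_\pi$ odd. Put $l=\kappa[y]/(\pi)$ and let $\eta\in l^\times$ be the class of $y$, so that
$$\pi(0)=N_{l/\kappa}(-\eta).$$
By (∗), the forms listed above become hyperbolic over $l$ when we set $y=\eta$.

If $\chi=0$, then $l$ contains every $\kappa_v$, hence contains $\tilde\kappa$. So $\pi(0)$ is a norm from $\tilde\kappa$.

If $\chi\neq0$, then $l$ contains $\kappa_\chi$. Hence $N_v\cong N_{v+\chi}$ over $l$ for $v\notin\{0,\chi\}$, and $N_v\perp\eta N_v$ is hyperbolic. So $-\eta$ is a norm from $l\kappa_v$ to $l$ for all these $v$. The compositum $l\tilde\kappa$ has degree at most 4 over $l$ and is generated by two of these fields. By (2) if the degree is 4, and trivially otherwise,
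$$-\eta\in l^{\times2}N_{l\tilde\kappa/l}\big((l\tilde\kappa)^\times\big).$$
Taking norms to $\kappa$ gives $\pi(0)\in\kappa^{\times2}N(\tilde\kappa^\times)$.

This proves (5). So $\rho$ induces a surjection $W(k,G)\to\Delta$.

### 5.4. Nontrivial examples in every characteristic

Triquadratic extensions with $\Delta\neq1$ exist in characteristic zero. This is due to Shapiro, Tignol and Wadsworth [STW, §5]; see also [Gi97, Proposition 3] and [BR, Theorem II]. It does not matter whether one intersects the norm groups of three generating quadratic subfields or of all seven, because the quaternion class $(\kappa_v,\lambda)$ is additive in $v$.

For such an extension, §§5.2 and 5.3 show that $C(\kappa)/R\ne1$. Hence the torus $C$ is not retract rational. By [Sa, Theorem 3.14], a torus over an infinite field is retract rational if and only if the flasque class of its character lattice is invertible. This condition depends only on the lattice with its action of $(\mathbb Z/2)^3$. So $C$ fails to be retract rational for *every* triquadratic extension, in any characteristic.

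Take a triquadratic extension $\tilde\kappa_0/\kappa_0$ of $\mathbb Q$ or of $\mathbb F_p(u)$, with associated torus $C_0$. Put $\kappa=\kappa_0(C_0)$ and $\tilde\kappa=\tilde\kappa_0(C_0)$. Let $(z_v)$ be the generic point of $C_0$ and let $\lambda$ be the common norm of the $z_v$.

Suppose that $\lambda=a^2N_{\tilde\kappa/\kappa}(b)$. By Hilbert's Theorem 90, there are $w_v\in\kappa_v^\times$ with
$$z_v=a\,N_{\tilde\kappa/\kappa_v}(b)\,w_v/\bar w_v .$$
The right side defines a morphism to $C_0$ from a quasi-trivial torus, which is open in an affine space. The equation says that this morphism has a rational section. Then $C_0$ is retract rational, a contradiction. So $\lambda$ is nontrivial in $\Delta(\tilde\kappa/\kappa)$. This proves Theorem 3. ∎

Theorem 1(b) follows from Theorem 3 and from Theorem 2 with $\kappa$ a prime field.

## 6. Proof of Theorem 1(a)

### 6.1. Reductions

Over a finite field, $G$ is quasi-split and $W(k,G)=1$. For infinite fields we reduce to characteristic zero, as is done for $E_{8,2}^{66}$ in [PTW] following Garibaldi.

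Let $O$ be a complete discrete valuation ring of characteristic zero with residue field $k$. Lift $G$ to a simply connected semisimple $O$-group $\mathcal G$. The schemes of parabolic subgroups are smooth and proper, so the generic fibre has the same Tits index as $G$. By [C+, Theorem A.10], there is a homomorphism
$$\mathcal G(\operatorname{Frac}O)/R\to G(k)/R$$
compatible with the reduction map $\mathcal G(O)\to G(k)$. It is onto by Hensel's lemma.

So we may assume that $\operatorname{char}k=0$. By the results listed in the introduction, only $E_{7,1}^{48}$ and ${}^2E_{6,1}^{35}$ remain.

**Lemma 6.1.** *Let $J$ be a connected reductive $k$-group and $\mu\colon J\to\mathbb G_m$ a character whose kernel $J_0$ satisfies $J_0(k)/R=1$. Let $D\subset k^\times$ be generated by the groups $N_{E/k}\big(\mu(\varphi(E^\times))\big)$, where $E/k$ is finite and $\varphi$ is a cocharacter of $J_E$. If $\mu(J(k))\subset D$, then $J(k)/R=1$.*

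*Proof.* The Gille–Merkurjev norm principle [Me1, Theorem 3.9] states that
$$N_{E/k}\big(\mu(RJ(E))\big)\subset\mu(RJ(k)).$$
Since $\varphi(E^\times)\subset RJ(E)$, we get $D\subset\mu(RJ(k))$. Hence $J(k)=RJ(k)\,J_0(k)=RJ(k)$. ∎

For a quadratic form $q$, let $\operatorname{Sim}(q)$ be its group of similarity factors. Let $\operatorname{Hyp}(q)$ be the group generated by the squares and by the norms from finite extensions over which $q$ is hyperbolic. By [PTW, §2],
$$\operatorname{Sim}(q)=\operatorname{Hyp}(q)\quad\text{if }\dim q=12\text{ and }q\text{ has trivial discriminant and Clifford invariant.} \tag{6}$$
The next lemma is proved in the same spirit.

**Lemma 6.2.** *Let $q$ have dimension 10, trivial discriminant, and Clifford invariant represented by a quaternion algebra $\mathcal Q$. Then $\operatorname{Sim}(q)\cap\operatorname{Nrd}(\mathcal Q^\times)\subset\operatorname{Hyp}(q)$.*

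*Proof.* Let $\lambda=\operatorname{Nrd}(y)$ be a nonsquare similarity factor. Put $k_1=k$ if $\mathcal Q$ is split, and $k_1=k(y)$ otherwise. Then $k_1$ splits $\mathcal Q$, and $\lambda$ is a norm from $k_1$. By Pfister's theorem on 10-dimensional forms with trivial invariants, the anisotropic part of $q_{k_1}$ is zero or similar to a 3-fold Pfister form.

Write the anisotropic part of $q$ as $q_1\perp q_2$, where $q_1$ is a multiple of the norm form of $k_1$ and $q_2$ stays anisotropic over $k_1$. If $k_1=k$, take $q_1=0$. Then $\lambda\in\operatorname{Sim}(q_1)$, so $\lambda\in\operatorname{Sim}(q_2)$ by Witt cancellation. If $q_2=0$, we are done.

Otherwise take a nonzero vector $x$ and a similitude $g$ of $q_2$ with multiplier $\lambda$. The vectors $x$ and $gx$ span a plane, because $\lambda$ is not a square. This plane is similar to the norm form of a quadratic extension $k_2$, and $\lambda$ is a norm from $k_2$. The form $q_2$ is isotropic over $k_2$, so $k_2\neq k_1$. Over $k_1k_2$ it is isotropic and similar to a Pfister form, hence hyperbolic. So $q$ is hyperbolic over $k_1k_2$. It follows that $\lambda\in\operatorname{Hyp}(q)$, directly if $k_1=k$ and by (2) otherwise. ∎

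In both remaining cases, let $S$ be a maximal split torus of $G$, let $L=Z_G(S)$, and let $M$ be the derived group of $L$. The group $M$ is simply connected. We number the simple roots as in Bourbaki.

### 6.2. The index $E_{7,1}^{48}$

The distinguished root is $\alpha_6$, and $M$ has inner type $D_5+A_1$. The positive weight spaces of $S$ in $\operatorname{Lie}G$ are two representations of $M$ defined over $k$. One is the vector representation of $D_5$. The other is the tensor product of a half-spin representation with the standard representation of $A_1$. Their Tits algebras are therefore trivial, so
$$M=\mathrm{Spin}(q)\times\mathrm{SL}_1(\mathcal Q)$$
with $q$ and $\mathcal Q$ as in Lemma 6.2.

The character lattice of a maximal torus of $L/S$ consists of the weights of $E_7$ whose $\alpha_6$-coefficient is zero. It is generated by the roots of $M$ and by $(\alpha_2+\alpha_5+\alpha_7)/2$. The latter is a weight of the tensor product of the vector representation with the standard one. Hence
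$$L/S=\big(\mathrm{SO}(q)\times\mathrm{SL}_1(\mathcal Q)\big)/\mu_2=J/\mathbb G_m,$$
where
$$J=\{(g,y)\in\mathrm{GO}^+(q)\times\mathrm{GL}_1(\mathcal Q):\mu(g)=\operatorname{Nrd}(y)\}.$$

Apply Lemma 6.1 to $J$ and the multiplier $\mu$. The kernel $\mathrm{SO}(q)\times\mathrm{SL}_1(\mathcal Q)$ is rational. The scalars show that $D$ contains the squares. If $q_E$ is hyperbolic, then $\mathcal Q_E$ is split, and
$$z\mapsto\big(\operatorname{diag}(zI_5,I_5),\operatorname{diag}(z,1)\big)$$
is a cocharacter of $J_E$ with multiplier $z$. So $\operatorname{Hyp}(q)\subset D$, and Lemma 6.2 gives $\mu(J(k))\subset D$. Thus $J(k)/R=1$. Since $J(k)\to(L/S)(k)$ is onto, $W(k,G)=1$ by (1) and Lemma 2.1.

### 6.3. The index ${}^2E_{6,1}^{35}$

The distinguished root is $\alpha_2$, and $S$ is the image of the highest coroot. Here $M=\mathrm{SU}(B,\tau)$, where $B$ has degree 6 over a quadratic extension $k_1$ of $k$. We have $M\cap S=\mu_2$, so
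$$L=(M\times\mathbb G_m)/\mu_2=\{g\in\mathrm{GU}(B,\tau):\operatorname{Nrd}(g)=\mu(g)^3\}.$$

The third exterior power representation of $M$ occurs as a weight space of $S$ in $\operatorname{Lie}G$. So its Tits algebra, the discriminant algebra of $(B,\tau)$, is split. Over $k_1$ this algebra is Brauer equivalent to $B^{\otimes3}$ [KMRT, §10]. Hence $B$ has index 1 or 3. By [CM], $M(k)/R$ is the reduced unitary Whitehead group of $B$. By Yanchevskiĭ's theorem, that group vanishes for square-free index [KMRT, §17]. So $M(k)/R=1$.

Apply Lemma 6.1 to $L$ and $\mu$. Again $D$ contains the squares. Let $\lambda\in\mu(L(k))$.

There is an extension $k'/k$ of odd degree with $B\otimes_kk'$ split. Indeed, take a Galois extension of $k$ that contains $k_1$ and splits $B$, and let $k'$ be the fixed field of a Sylow 2-subgroup. Over $k'$, the involution $\tau$ is adjoint to a hermitian form $h$ of rank 6. The quadratic form $q_h(x)=h(x,x)$ has dimension 12 and trivial discriminant. Its Clifford invariant is the class of the discriminant algebra [KMRT, §10], so it is trivial as well. By (6),
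$$\lambda\in\operatorname{Sim}(q_h)=\operatorname{Hyp}(q_h)\subset k'^\times .$$

Suppose that $q_h$ is hyperbolic over a finite extension $E/k'$. Then either $k_1\otimes_kE$ is split or $h_E$ is hyperbolic. In both cases $L_E$ has a cocharacter $z\mapsto\operatorname{diag}(z,z,z,1,1,1)$ with multiplier $z$. Therefore $N_{k'/k}(\operatorname{Hyp}(q_h))\subset D$, and in particular $\lambda^{[k':k]}\in D$. The exponent is odd and $D$ contains the squares, so $\lambda\in D$.

Thus $L(k)/R=1$, and $W(k,G)=1$ by (1) and Lemma 2.1. This completes the proof of Theorem 1. ∎
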